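\documentclass[12pt]{article}

\usepackage{amssymb,amsthm,amsmath}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\aA}{\mathbb{A}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\trdeg}{\operatorname{trdeg}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}

\title{Rationally equivalent points on hypersurfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine exactly which points are rationally equivalent on a very general hypersurface $X \subset \PP^n$ of degree $d \geq n + 64\lceil \sqrt{2n}\,\rceil$. Every equivalence is cut out by trees of rational normal curves of degree at most $(n-1)/(d-n-1)$. It follows that rational equivalence is a Zariski closed relation on $X$, that all classes but one are finite, and that the points equivalent to some other point lie in a proper closed subset. Geometric descriptions in the literature require $d$ to be at least about $3n/2$, where only lines occur. We also classify relations among more than two points. The proof rests on projective duality and a Lefschetz-type theorem for $0$-cycles.
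\end{abstract}

\section{Introduction}

This paper concerns rational equivalence of points on a very general complex hypersurface $X \subset \PP^n$ of degree $d$, where $n \geq 3$. Voisin \cite{V1,V2} proves that distinct points of $X$ are inequivalent if $d \geq 2n+1$, and Chen, Lewis and Sheng \cite{CLS} extend this to $d = 2n$. In lower degree equivalent points exist, and Chen, Lewis and Sheng conjecture that every equivalence class has dimension at most $2n-1-d$. Riedl and Yang \cite{RY} prove this with their Grassmannian technique.

A dimension bound does not say where the equivalent points are. Rational equivalence is a countable union of closed conditions, so even a class of dimension zero could be Zariski dense. Lang's conjecture that rational curves are not dense on a variety of general type suggests the following.

\begin{question}
\label{ques}
Let $d \geq n+2$. Which pairs of points of $X$ are rationally equivalent? Are the points that are equivalent to another point contained in a proper closed subset?
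\end{question}

Coskun and Riedl \cite{CR} show that for $d \geq (3n+3)/2$ all such points lie on lines meeting $X$ in at most two points. Bastianelli and Pacienza \cite{BP} locate the positive-dimensional classes on complete intersections in the corresponding range. The slope $3/2$ is the limit of any description by lines (see Proposition \ref{prop-sharp}). We answer Question \ref{ques} down to the optimal slope $1$.

We use cycles with rational coefficients. By Roitman's theorem \cite{Ro}, $\CH_0(X)$ has no torsion when $X$ is smooth, so this does not change which points are equivalent. Let $H$ be the hyperplane class and put $o_X = \frac1d H^{n-1} \cap [X]$. A \emph{relation} on $X$ is a $0$-cycle whose class is a multiple of $o_X$. Thus $p-p'$ is a relation exactly when $p$ and $p'$ are rationally equivalent. A reduced curve $T \subset \PP^n$ \emph{cuts out} a $0$-cycle $z$ on $X$ if there is an equality of cycles
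\begin{equation}
\label{eq-cut}
z = \sum \lambda_i \, (C_i \cdot X) + z', \qquad \lambda_i \in \QQ,
\end{equation}
where the $C_i$ are the components of $T$ not contained in $X$, and $z'$ is supported on the components contained in $X$. A connected reduced curve has \emph{minimal degree} if its degree equals the dimension of its linear span. Such a curve is a tree of rational normal curves.

\begin{theorem}
\label{thm-main}
Let $1 \leq k \leq n$, and let $X \subset \PP^n$ be a very general hypersurface of degree $d \geq n + 64 \lceil \sqrt{kn}\, \rceil$. A $0$-cycle supported on at most $k$ points of $X$ is a relation if and only if it is cut out by a disjoint union of at most $k$ curves of minimal degree, each of degree at most
\[ \frac{n+k-3}{d-n-1}. \]
\end{theorem}

The points are arbitrary, and there is no bound on the coefficients of the cycle. Taking $k=2$ gives the following.

\begin{corollary}
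\label{cor-main}
Let $X \subset \PP^n$ be a very general hypersurface of degree $d \geq n + 64\lceil \sqrt{2n}\,\rceil$.
\begin{enumerate}
\item The rationally equivalent pairs form a Zariski closed subset of $X \times X$.
\item Apart from the set of points of class $o_X$, all equivalence classes of points are finite, of bounded cardinality.
\item The points equivalent to some other point lie in a closed subset of codimension at least $d-n-1$ in $X$.
\end{enumerate}
\end{corollary}

We have not optimized the constant $64$, and our range of degrees is larger than that of \cite{CR} only for large $n$. We do not settle Question \ref{ques} in the remaining $O(\sqrt n)$ degrees above $n+1$.

Theorem \ref{thm-main} is deduced from a statement that allows any number of points and also covers special hypersurfaces. It describes the relations that appear beyond the range of Fakhruddin's linear independence theorem \cite{Fa}.

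\begin{theorem}
\label{thm-general}
Let $X \subset \PP^n$ be defined by a nonzero form of degree $d$ whose coefficients generate a field of transcendence degree at least $\binom{n+d}{n} - \delta$ over $\QQ$, where $\delta \geq 0$. Let $k \geq 1$, put $q = \lceil \sqrt{kn+\delta}\, \rceil$, and suppose $d \geq n+64q$. Then every relation supported on at most $k$ points of $X$ is cut out by a curve of degree less than $2q$.
\end{theorem}

The main new ingredient is a Lefschetz-type theorem. Paranjape \cite[Section 3]{P} uses Roitman's results to show that linearly independent points remain independent in the Chow group of a very general non-Fano hypersurface through them. We need to treat points in special position, with arbitrary tangency conditions.

\begin{theorem}
\label{thm-lefschetz}
Let $A \subset \PP^n$ be a possibly reducible or nonreduced curve defined by forms $u_1, \dots, u_{n-1}$ of degrees $a_1, \dots, a_{n-1}$. Let $f$ be a form of degree $d \geq 2 + \sum (2a_i-1)$ that vanishes on no component of $A$, and let $X$ be defined by a very general member of $f + (u_1, \dots, u_{n-1})_d$. Then every relation on $X$ supported on $A \cap X$ is cut out by $A_{\mathrm{red}}$.
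\end{theorem}

When $A$ is a line the hypothesis reads $d \geq n+1$. This is optimal, since all points of a Fano hypersurface are equivalent.

In Section \ref{sec-technique} we show that a relation holding on a family of small codimension must hold on a large linear system of hypersurfaces in more variables. In Section \ref{sec-reciprocity} we determine the relations that can hold on such a linear system, and prove Theorem \ref{thm-lefschetz}. Section \ref{sec-cycles} combines the two steps and gives examples.

\section{The Technique}
\label{sec-technique}

The idea of lowering the codimension of a locus by adding variables is due to Riedl and Yang \cite{RY}. We allow the new variables to have higher degree, and we study the conormal space of the enlarged locus by means of multiplication maps like those of Clemens and Ran \cite{ClR}. The conclusion resembles a step in Otwinowska's work \cite{O}, where Hodge loci are shown to contain a translate of the square of an ideal. Here it comes from projective duality.

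Let $S = \CC[x_0, \dots, x_n]$, and let $R = S[\tau_1, \dots, \tau_s]$, where $\tau_i$ has degree $\beta_i$ with $1 \leq \beta_i \leq d$. Fix a $0$-cycle $z$ on $\PP^n$, with support $\Xi$, and let $M \subset S$ be the ideal of $\Xi$. Put $\widetilde{M} = M \oplus (\tau_1, \dots, \tau_s) \subset R$. If $F \in \widetilde{M}_d$ and $x \in S_1$ has no zero on $\Xi$, we may regard $z$ as a cycle on $\Spec R/(F,x-1)$ lying in the locus $\tau = 0$. We say that $F$ \emph{kills} $z$ if this cycle is rationally equivalent to zero for every such $x$.

Since $o_X$ can be supported on any hyperplane section, the equation of $X$ kills every relation on $X$. By pushforward, $F$ kills $z$ whenever the form $F(x,0) \in S_d$ does. The next lemma is standard.

\begin{lemma}
\label{lem-special}
Let $\mathcal{Y} \to B$ be a separated morphism of finite type, where $B$ is an irreducible complex variety, and let $\zeta$ be a linear combination of sections. If $\zeta$ is rationally equivalent to zero on the very general fiber, then it is so on every geometric fiber.
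\end{lemma}
\begin{proof}
The data are defined over a countable field, so the hypothesis gives the vanishing on the geometric generic fiber. Now apply the specialization homomorphisms of \cite[Section 20.3]{Fu}.
\end{proof}

\begin{theorem}
\label{thm-technique}
Let $Z \subset M_d$ be an irreducible closed cone of codimension $c$, all of whose members kill $z$. For general $f \in Z$ there exist $F \in R_d$ with $F(x,0) = f$ and subspaces $K_i \subset M_{\beta_i}$ such that:
\begin{enumerate}
\item the codimensions of the $K_i$ in $M_{\beta_i}$ have sum at most $c$;
\item if $J \subset R$ is the ideal generated by the $K_i$ and the $\tau_i$, then every member of $F + (J^2)_d$ kills $z$.
\end{enumerate}
\end{theorem}
\begin{proof}
We twice use the following fact: in a smooth family of linear maps of constant rank, every tangent vector at a map $\mu$ sends $\ker \mu$ into the image of $\mu$.

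The group $G = \bigoplus M_{\beta_i}$ acts on $R$ by $\tau_i \mapsto \tau_i + g_i$, fixing $z$. Put $Z_0 = Z + (\tau_1, \dots, \tau_s)_d$, and let $\widetilde{Z} \subset \widetilde{M}_d$ be the closure of $G \cdot Z_0$. This is an irreducible cone, and its members kill $z$ by Lemma \ref{lem-special}. Take a general $F \in Z_0$, and let $f$ and $P_i$ be the restrictions of $F$ and $\partial F/\partial \tau_i$ to $\tau = 0$. By generic smoothness and $G$-equivariance, $\widetilde{Z}$ is smooth at $F$ and
\[ T_F \widetilde{Z} = T_f Z + \sum_i M_{\beta_i} P_i + (\tau_1, \dots, \tau_s)_d . \]

Let $N_i = M_d/(T_fZ + \sum_{l \leq i} M_{\beta_l}P_l)$, and let $K_i$ be the kernel of multiplication by $P_i$ from $M_{\beta_i}$ to $N_{i-1}$. Its codimension is $\dim N_{i-1} - \dim N_i$, which proves (1). The form $P_i$ is general once $f, P_1, \dots, P_{i-1}$ are fixed. The fact above therefore shows that $K_i S_{d-\beta_i}$ maps to zero in $N_i$. Hence $J_d \subset T_F \widetilde{Z}$.

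If $\widetilde{Z} = \widetilde{M}_d$, then (2) is clear. Otherwise let $w$ be a general functional on $\widetilde{M}_d$ vanishing on $T_F\widetilde{Z}$. Up to the action of $G$, the pair $(F,w)$ is a general point of the conormal variety of $\widetilde{Z}$. By the biduality theorem \cite[Chapter 1]{GKZ}, the annihilator $\Lambda$ of the tangent space at $w$ to the dual cone $\widetilde{Z}^\vee$ satisfies $F \in \Lambda \subset \widetilde{Z}$.

For each $a$, a functional $w'$ on $\widetilde{M}_d$ defines a pairing $\widetilde{M}_a \times R_{d-a} \to \CC$ by $(u,v) \mapsto w'(uv)$. Its rank is constant for $w' \in \widetilde{Z}^\vee$ near $w$. Since $w(J_d) = 0$, the spaces $J_a$ and $J_{d-a}$ lie in its left and right kernels at $w' = w$. Thus every tangent vector to $\widetilde{Z}^\vee$ at $w$ vanishes on $J_aJ_{d-a}$. We conclude that $(J^2)_d \subset \Lambda$, which proves (2).
\end{proof}

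\section{Reciprocity}
\label{sec-reciprocity}

We keep the notation $R$, $z$, $\Xi$ of Section \ref{sec-technique}, and prove the following stronger form of Theorem \ref{thm-lefschetz}.

\begin{theorem}
\label{thm-descent}
Let $I \subset R$ be generated by forms $u_1, \dots, u_j$ of positive degrees $a_1, \dots, a_j$, of which $a_j$ is the largest. Suppose that $I$ contains every $\tau_i$, and that its zero set is a curve $A \subset \PP^n$ of pure dimension one containing $\Xi$. Let $d \geq 2 + \sum (2a_i-1)$, let $F \in \widetilde{M}_d$, and let $X \subset \PP^n$ be defined by $f = F(x,0)$. If every member of $F + ((u_j) + I^2)_d$ kills $z$, then $A$ cuts out $z$ on $X$.
\end{theorem}

We will degenerate to a hypersurface in $A \times \aA^j$ and evaluate a Milnor symbol on $z$. The resulting invariant is tropical in nature. Compare the tropical version of Mumford's theorem in \cite{M}.

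Let $E$ be an algebraic closure of $\CC(t)$. Let $K$ be the field of Hahn series with coefficients in $E$ and exponents in $\QQ^j$, ordered lexicographically. It is algebraically closed. Write $\nu$ for its valuation, and $\epsilon_1, \dots, \epsilon_j$ for the monomials whose exponents are the standard basis vectors, so that $\nu(\epsilon_i) > 0$. Given a homomorphism $\psi: E^* \to \QQ$, define a homomorphism
\[ L: K^* \to \QQ^{j+1}, \qquad L(a) = \big(\nu(a), \ \psi(\text{leading coefficient of } a)\big). \]
Let $C$ be a smooth projective curve over $K$, and choose a uniformizer $\pi$ at each point $P \in C(K)$. For $h = \pi^e h_0 \in K(C)^*$ with $h_0$ a unit at $P$, put
\[ \nu_P(h) = \big(e, \nu(h_0(P))\big), \qquad L_P(h) = \big(e, L(h_0(P))\big) \in \QQ^{j+2} . \]
With the lexicographic order on $\ZZ \times \QQ^j$, the map $\nu_P$ is a valuation, trivial on $E$, with residue field $E$. If $\nu_P(h) = 0$ and $h$ has residue $c$, then $L_P(h) = (0, \dots, 0, \psi(c))$. In particular, $L_P$ sends all elements of valuation zero into a single line.

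\begin{lemma}
\label{lem-reciprocity}
For $h_0, \dots, h_{j+1} \in K(C)^*$ we have
\[ \sum_{P \in C(K)} \det\big(L_P(h_0), \dots, L_P(h_{j+1})\big) = 0 . \]
\end{lemma}
\begin{proof}
For $a \in K \setminus \{0,1\}$, the vectors $L(a)$ and $L(1-a)$ are dependent. Indeed, one of them vanishes if $a$ or $1-a$ has positive valuation, they are equal if $\nu(a) < 0$, and otherwise both lie on the last coordinate axis. So $\det \circ L$ defines a homomorphism $\theta: K^M_{j+1}(K) \to \QQ$ on Milnor $K$-theory. Suslin's form of Weil reciprocity \cite[Section 7.4]{GS} states that the tame symbols $\partial_P: K^M_{j+2}(K(C)) \to K^M_{j+1}(K)$ have sum zero. The determinant at $P$ equals $\theta(\partial_P\{h_0, \dots, h_{j+1}\})$, because both expressions are multilinear and alternating, and they agree when $h_1, \dots, h_{j+1}$ are units at $P$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-descent}]
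Let $A_1, \dots, A_r$ be the components of $A$ not contained in $X$, and let $A_X$ be the union of the others. Put $\Delta = \bigcup (A_i \cap X)$ and $B = \Delta \cap A_X$. Choose a general hyperplane at infinity and dehomogenize. Let $\ell$ be a general affine linear function on $\aA^n$. Then $\Delta \subset \aA^n$, and $\ell$ is injective on $\Delta$. At each point at infinity of the normalization $\widetilde{A}_i$, the function $\ell$ has a pole and $f/\ell^d$ is a unit.

Let $z_0 = \sum n_p\, p$ be the part of $z$ outside $A_X$. It is supported on $\Delta$. Let $\chi$ be any $\QQ$-linear functional on the space of $0$-cycles of $\aA^1$ that vanishes on the cycles $\ell_*(A_i \cdot X)$ and on the points of $\ell(B)$. Since $\ell$ is injective on $\Delta$, it suffices to prove that $\chi(\ell_* z_0) = 0$.

\medskip
\noindent\emph{Step 1: the choice of $\psi$.}
For $c \in E^*$ lying in a finite extension $E'$ of $\CC(t)$, set
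\[ \psi(c) = \frac{\chi\big(\dv_{\aA^1} N_{E'/\CC(t)}(c)\big)}{[E':\CC(t)]} . \]
This does not depend on $E'$, and it defines a homomorphism that vanishes on $\CC^*$. Put $y = \ell - t$ and $g = f - y$. For a complex point $p \in \aA^n$ we have $\psi(y(p)) = \chi(\ell_* p)$. In particular,
\begin{equation}
\label{eq-psi1}
\psi(y(p)) = 0 \quad \text{for } p \in B .
\end{equation}
We also have
\begin{equation}
\label{eq-psi2}
\psi(f(p)) = 0 \quad \text{for } p \in \widetilde{A}_i(E) \text{ with } y(p) = 0 \text{ or } g(p) = 0 .
\end{equation}
To see this, note that such a point satisfies $\phi(p) = t$, where $\phi$ is $\ell$ or $\ell - f$. It is therefore a generic point of $A_i$, and $f(p) \neq 0$. In both cases $\phi$ is a finite map from the affine part of $\widetilde{A}_i$ to $\aA^1$, and the norm of $f$ along $\phi$ has divisor $\phi_*(A_i \cdot X)$. This equals $\ell_*(A_i \cdot X)$, since $\phi$ and $\ell$ agree at the zeros of $f$.

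\medskip
\noindent\emph{Step 2: the degeneration.}
Let $m_i = \lfloor d/a_i \rfloor$. Then $d \leq m_i a_i + a_i - 1 \leq m_i(2a_i-1)$, so
\begin{equation}
\label{eq-interior}
\frac1d + \sum_{i=1}^j \frac{1}{m_i} < 1 .
\end{equation}
In particular $m_i \geq 2$. Put $u_i' = u_i$ for $i<j$ and $u_j' = u_j - \sum_{i<j} u_i$. For the moment regard $t$ and the $\epsilon_i$ as complex parameters, and let
\[ \Phi(v) = y \Big( \prod_{i=1}^j (1+v_i) - 1 \Big) + \sum_{i=1}^j \epsilon_i v_i^{m_i} . \]
For $\rho \neq 0$, the polynomial $\Phi(u'/\rho)$ has degree at most $d$. Its part linear in $u'$ is $yu_j/\rho$, so its homogenization in degree $d$ lies in $(u_j) + I^2$. Consider the family of subschemes of $\aA^{n+s} \times \aA^j$ with parameters $(\rho,t,\epsilon)$ given by
\[ \rho v_i = u_i' \quad (1 \leq i \leq j), \qquad F + \Phi(v) = 0 . \]
Each fiber contains $z$, placed at $v=0$. By hypothesis $z$ is rationally equivalent to zero on the fibers with $\rho \neq 0$. By Lemma \ref{lem-special}, the same holds on the fiber over the $K$-point $(0,t,\epsilon)$. Setting $T_i = 1+v_i$, the support of this fiber is the subset $Y$ of $((A \cap \aA^n) \times \aA^j)_K$ defined by
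\begin{equation}
\label{eq-Y}
g + y\,T_1 \cdots T_j + \sum_{i=1}^j \epsilon_i (T_i-1)^{m_i} = 0 .
\end{equation}
Let $U \subset Y$ be the open set of points that do not lie over $A_X$ and satisfy $yT_1 \cdots T_j \neq 0$. The restriction of $z$ to $U$ is $z_0$. Hence $z_0$ is a linear combination of divisors of rational functions on integral curves in $U$.

\medskip
\noindent\emph{Step 3: the boundary.}
Put $Q_i = \epsilon_i T_i^{m_i}$. Let $C$ be the smooth projective model of an integral closed curve in $U$, and let $P \in C(K)$ be a point that does not map into $U$. We claim that
\begin{equation}
\label{eq-claim}
L_P(y), \ L_P(Q_1), \ \dots, \ L_P(Q_j) \quad \text{are linearly dependent.}
\end{equation}
The projection of $C$ to $A$ lifts to some $\widetilde{A}_h$. Let $p \in \widetilde{A}_h(E)$ be the center of $\nu_P$. A function on $(\widetilde{A}_h)_E$ that is a unit at $p$ has valuation zero, and its residue is its value at $p$.

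If $p$ lies over $B$, then $L_P(y) = 0$ by \eqref{eq-psi1}. If $g(p) = 0$, then $y(p) = f(p)$, and $L_P(y) = 0$ by \eqref{eq-psi2}. So we assume that neither holds. Put $Q_0 = y^d$ if $p$ is at infinity, and $Q_0 = 1$ otherwise. Then $g/Q_0$ is a unit at $p$, and $\nu_P(Q_0) = \min(0, d\,\nu_P(y))$. Let
\[ \mu = \min_{0 \leq i \leq j} \nu_P(Q_i) \leq 0 . \]

The integers $\ord_P y, \ord_P T_1, \dots, \ord_P T_j$ are not all zero. Otherwise $P$ would map to a point of $Y$ with $yT_1 \cdots T_j \neq 0$. Being outside $U$, this point would lie over $B$, and so would $p$. By \eqref{eq-interior}, the number $\ord_P(yT_1 \cdots T_j)$ is a convex combination, with positive coefficients, of
\[ 0, \quad \ord_P (y^d), \quad \ord_P Q_1, \quad \dots, \quad \ord_P Q_j . \]
These are not all equal, so it exceeds their minimum. Thus $\nu_P(yT_1 \cdots T_j) > \mu$.

Next, the difference $\epsilon_i(T_i-1)^{m_i} - Q_i$ has positive valuation if $\nu_P(T_i) \geq 0$, and has valuation greater than $\nu_P(Q_i)$ if $\nu_P(T_i) < 0$. Equation \eqref{eq-Y} now gives
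\[ \nu_P(g + Q_1 + \dots + Q_j) > \mu . \]
So at least two of $Q_0, \dots, Q_j$ have valuation $\mu$. There are three cases.
\begin{itemize}
\item Three or more do. Their ratios give two independent Laurent monomials in $y, Q_1, \dots, Q_j$ of valuation zero. The images of these under $L_P$ lie on one line, which gives \eqref{eq-claim}.
\item Only $Q_i$ and $Q_l$ do, with $i,l \geq 1$. Then $Q_i/Q_l$ has residue $-1$, so $L_P(Q_i) = L_P(Q_l)$.
\item Only $Q_0$ and $Q_i$ do. If $\nu_P(y) = 0$, then $y$ and $Q_i$ both have valuation zero, which gives \eqref{eq-claim}. If not, then $p$ is at infinity or $y(p) = 0$. The residue of $Q_i/Q_0$ is $-(g/Q_0)(p)$, which lies in $\CC^*$ in the first case and equals $-f(p)$ in the second. By \eqref{eq-psi2}, $L_P(Q_i) = L_P(Q_0)$, and this is a multiple of $L_P(y)$.
\end{itemize}
This proves the claim.

\medskip
\noindent\emph{Step 4: conclusion.}
For $x \in U(K)$ put $\Theta(x) = \det(L(y(x)), L(Q_1(x)), \dots, L(Q_j(x)))$, and extend $\Theta$ linearly to $0$-cycles. Let $C$ be as in Step 3 and let $\varphi \in K(C)^*$. Apply Lemma \ref{lem-reciprocity} to $\varphi, y, Q_1, \dots, Q_j$. A point $P$ mapping to $x \in U$ contributes $\ord_P(\varphi)\,\Theta(x)$, and the other points contribute zero by \eqref{eq-claim}. So $\Theta$ vanishes on cycles rationally equivalent to zero on $U$, and $\Theta(z_0) = 0$.

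At each point of $z_0$ we have $Q_i = \epsilon_i$ and $y \in E^*$. Therefore
\[ 0 = (-1)^j\, \Theta(z_0) = \sum n_p\, \psi(y(p)) = \chi(\ell_* z_0). \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-lefschetz}]
Choose a countable field over which $f$, the $u_i$ and the points of $A \cap X$ are defined. The members of $f + (u_1, \dots, u_{n-1})_d$ that are generic over this field are conjugate under automorphisms of $\CC$ fixing it. So a relation on one of them supported on $A \cap X$ is a relation on all of them, and by Lemma \ref{lem-special} it is killed by every member. Apply Theorem \ref{thm-descent} with $s = 0$.
\end{proof}

\section{$0$-cycles}
\label{sec-cycles}

Write $h_V$ for the Hilbert function of a reduced subscheme $V \subset \PP^n$. We use two elementary bounds. If $\dim V \geq i$, then $h_V(b) \geq \binom{b+i}{i}$. If $V$ is a curve of degree $e$, then taking a general hyperplane section gives
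\begin{equation}
\label{eq-hilbert}
h_V(b) \geq \sum_{l=0}^{b} \min(l+1,e) .
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-general}]
Let $f$ be the equation of $X$, and let $z$ be a relation whose support $\Xi$ has at most $k$ points. These points are defined over an algebraically closed field $\Bbbk$ of transcendence degree at most $kn$. Let $Z \subset M_d$ be the smallest closed cone defined over $\Bbbk$ that contains $f$. It is irreducible, of codimension at most $kn+\delta \leq q^2$ in $S_d$. So its codimension in $M_d$ is at most $q^2 - h_\Xi(d)$.

Up to scalars, the very general members of $Z$ are conjugates of $f$ under automorphisms of $\CC$ over $\Bbbk$. They kill $z$, so all members of $Z$ do. The conclusion we want is invariant under these automorphisms, so we may replace $f$ by a conjugate to which Theorem \ref{thm-technique} applies.

For $2 \leq i < 2q$, let $b_i$ be the least positive integer $b$ with $\binom{b+i}{i} > q^2$. For $i \geq 2q$, put $b_i = 1$. Then $b_i \leq b_2 < \sqrt2\, q$. We claim that
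\[ \beta := \sum_{i \geq 2} (b_i-1) \leq 13q . \]
Indeed, $\beta$ counts the pairs $(i,b)$ with $2 \leq i < 2q$, $b \geq 1$ and $\binom{b+i}{i} \leq q^2$. Fewer than $2q$ of them have $b=1$. If $\min(i,b)$ is $2$ or $3$, then $\max(i,b) < \sqrt2\,q$, which leaves fewer than $6q$ pairs. If $\min(i,b) \geq 4$, then $\max(i,b)^4 < 24q^2$, which leaves fewer than $5q$ pairs.

Apply Theorem \ref{thm-technique} with $q$ new variables of degree one, and one new variable of degree $b_i$ for each $2 \leq i < 2q$. We obtain $F$ and $J$. For $2 \leq i < 2q$, let $W_i \subset J \cap S_{b_i}$ be the subspace attached to the corresponding variable. Since $h_\Xi(b_i) \leq h_\Xi(d)$, it has codimension at most $q^2$ in $S_{b_i}$. One of the first $q$ subspaces has codimension at most $q$ in $M_1$. Since $h_\Xi(1) \leq \min(k,n+1) \leq q$, it has codimension at most $2q$ in $S_1$. Take it to be $W_i$ for all $i \geq 2q$. By the choice of the $b_i$,
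\[ \dim V(W_i) < i \quad \text{for all } i \geq 2 . \]
Let $T$ be the union of the one-dimensional components of $V(W_2)$. We have $h_T(b_2) \leq q^2 < \binom{b_2+2}{2}$, so $\deg T \leq b_2 < 2q$ by \eqref{eq-hilbert}. We show that $T$ cuts out $z$.

For $l = 1, \dots, n-2$ in turn, choose a general $u_l \in W_{n-l}$. It vanishes on no component of $V(u_1, \dots, u_{l-1})$ or of $X \cap V(u_1, \dots, u_{l-1})$. Hence $\Sigma = V(u_1, \dots, u_{n-2})$ is a surface and $\Sigma \cap X$ is a curve. Choose a general $u$ in the span of $S_1 W_2$. Then $A = \Sigma \cap V(u)$ is a curve containing $\Xi$. Let $I$ be generated by the $\tau_i$, by $u_1, \dots, u_{n-2}$, and by $u^2$. The last generator has the largest degree, and $(u^2) + I^2 \subset J^2$. Summing over the degrees $a$ of these generators gives
\begin{align*}
2 + \sum (2a-1) &\leq 2 + q + (2\beta + 2q-2) + (2\beta + n-2) + (4b_2+3) \\
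&= n + 3q + 4\beta + 4b_2 + 1 \leq n + 64q .
\end{align*}
By Theorem \ref{thm-descent}, the curve $A$ cuts out $z$.

It remains to remove the components of $A$ that move with $u$. The linear system spanned by $S_1W_2$ embeds $\PP^n \setminus V(W_2)$. By Bertini's theorem, each component $\Sigma'$ of $\Sigma$ contains exactly one component of $A$ outside $T$, and this component differs from the cycle $\Sigma' \cdot V(u)$ by a cycle on $T$. It is not contained in $X$, since $\Sigma \cap X$ is a fixed curve. Let $T_X$ be the union of the components of $T$ contained in $X$. On $\PP^n \setminus T_X$ we obtain an equality of cycles
\[ z = \gamma \cdot X + (\sigma \cdot V(u)) \cdot X = \gamma \cdot X + (\sigma \cdot X) \cdot V(u), \]
where $\gamma$ is a $1$-cycle on $T$ and $\sigma$ is a $2$-cycle on $\Sigma$. All intersections here are proper, so they commute \cite[Section 2.4]{Fu}.

Let $D$ be a component of $\Sigma \cap X$ not contained in $T$. As $u$ is general, it vanishes at a point of $D$ outside $\Xi$, $T$, and the other components of $\Sigma \cap X$. Comparing coefficients at this point shows that $D$ does not occur in $\sigma \cdot X$. So $\sigma \cdot X$ is supported on $T_X$, and $z = \gamma \cdot X$ away from $T_X$.
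\end{proof}

Before proving Theorem \ref{thm-main}, we recall the structure of curves of minimal degree. Let $T$ be a connected reduced curve of degree $e$, and order its components $C_1, \dots, C_m$ so that each partial union is connected. Adding $C_i$ raises the dimension of the span by at most $\deg C_i$, so $T$ spans a space of dimension at most $e$. If equality holds, then each $C_i$ is a rational normal curve, and for $i \geq 2$ its span meets the span of the earlier components in one point. It follows by induction that $h_T(d) = ed+1$.

Rational normal curves of degree $a$ in $\PP^n$ depend on $(n+1)(a+1)-4$ parameters, and those meeting a given curve depend on at most $(n+1)a-1$. So curves of minimal degree $e$ with $m$ components depend on at most $(n+1)(e+1)-3-m$ parameters.

\begin{proof}[Proof of Theorem \ref{thm-main}]
For any curve $C \subset \PP^n$, the pullback of $[C]$ to $X$ is $d \deg(C)\, o_X$. If $C \subset X$, this pullback is also $d\, (H \cdot C)$. Hence
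\begin{equation}
\label{eq-canonical}
H \cdot C = \deg(C)\, o_X \quad \text{for every curve } C \subset X .
\end{equation}
In particular, points on rational curves in $X$ have class $o_X$. So every cycle cut out by a union of rational curves is a relation.

For the converse, assume that the coefficients of the equation $f$ of $X$ are algebraically independent over $\QQ$. Put $q = \lceil \sqrt{kn}\,\rceil$, so that $k \leq q$. Let $z$ be a relation with support $\Xi$ of at most $k$ points. By Theorem \ref{thm-general}, it has an expression \eqref{eq-cut} involving a curve of degree less than $2q$. Discard the $C_i$ with $\lambda_i = 0$, and then discard the connected components that miss $\Xi$. What remains still cuts out $z$, contains $\Xi$, and has at most $k$ connected components.

Let $T$ be one of them. Say it has degree $e$, has $m$ irreducible components, and spans a $\PP^r$. Let $\Bbbk$ be the smallest algebraically closed field over which these components and the points of $\Xi \cap T$ are defined. If $C$ is a component of $T$ not contained in $X$, then by \eqref{eq-cut} every point of $C \cap X$ lies in $\Xi$ or on another component of $T$. Such points are defined over $\Bbbk$. So the pullback of $f$ to the normalization of each component is a scalar multiple of a section defined over $\Bbbk$. After adjoining $m$ scalars to $\Bbbk$, the image of $f$ in $(S/I_T)_d$ is thus defined. This gives
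\[ \trdeg_\QQ \Bbbk(f) \leq \trdeg_\QQ \Bbbk + m + \dim S_d - h_T(d). \]
Since $\QQ(f)$ has transcendence degree $\dim S_d$, we find
\begin{equation}
\label{eq-count}
0 \leq \trdeg_{\QQ(f)} \Bbbk(f) \leq \trdeg_\QQ \Bbbk + m - h_T(d) .
\end{equation}

Suppose that $r < e$. Then $r \geq 2$. An integral curve of degree $a \leq e$ in $\PP^r$ is determined by a birational plane model of degree $a$ together with $r-2$ sections of a line bundle of degree $a$ on its normalization. So it depends on at most $a(a+3)/2 + r(a+1) \leq 4ea$ parameters. Adding the choice of $\PP^r$ and of the points, we get
\[ \trdeg_\QQ \Bbbk \leq (r+1)(n-r) + 4e^2 + k \leq en + 4e^2 + k . \]
By \eqref{eq-hilbert}, $h_T(d) \geq ed - e^2/2$. Now \eqref{eq-count} gives $d - n \leq 9e/2 + k + 1 \leq 11q$, a contradiction.

So $T$ has minimal degree. Then $\trdeg_\QQ \Bbbk \leq (n+1)(e+1) - 3 - m + k$ and $h_T(d) = ed+1$, and \eqref{eq-count} becomes
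\begin{equation}
\label{eq-final}
0 \leq \trdeg_{\QQ(f)} \Bbbk(f) \leq n + k - 3 - e(d-n-1) .
\end{equation}
This is the required bound on $e$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-main}]
Let $\mathcal{E} \subset X \times X$ be the set of equivalent pairs. By Theorem \ref{thm-main} and its proof, $(p,p') \in \mathcal{E}$ if and only if $p-p'$ is cut out by a union of rational normal curves of total degree at most $2(n-1)/(d-n-1)$. The tuples consisting of $p$, $p'$ and such curves are parameterized by a scheme of finite type. Whether \eqref{eq-cut} can be solved depends only on which curves lie in $X$, on the intersection multiplicities of the others with $X$, and on the incidences among the intersection points, the curves, $p$ and $p'$. These data are constant on the pieces of a finite constructible partition. So $\mathcal{E}$ is constructible. It is also a countable union of closed subsets, as is true for any projective variety. Since $\CC$ is uncountable, $\mathcal{E}$ is closed. This proves (1).

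By (1), an infinite class contains a curve, so its points have class $o_X$ by \eqref{eq-canonical}. The finite fibers of the projection $\mathcal{E} \to X$ have bounded cardinality. This proves (2).

The points equivalent to some other point form a constructible set. By \eqref{eq-final} with $k=2$ and $e \geq 1$, the coordinates of each of them have transcendence degree at most $2n-d$ over $\QQ(f)$. So the closure of this set has dimension at most $2n-d$, which proves (3).
\end{proof}

We finish by showing that curves of higher degree do occur. In the range of Corollary \ref{cor-main}, the next result comes close to the degree bound of Theorem \ref{thm-main}. With $e=2$, it shows that the description in \cite{CR} fails for all $n+2 \leq d \leq 3n/2 - 3$.

\begin{proposition}
\label{prop-sharp}
Let $d \geq n+2$ and $e \geq 1$ satisfy $e(d-n+e+1) \leq n$, and let $X \subset \PP^n$ be a general hypersurface of degree $d$. There are a point $p \in X$ and a rational normal curve $C$ of degree $e$ with $C \cdot X = ed\,p$. In particular $p$ has class $o_X$. If $e \geq 2$, we may choose $p$ so that no line through $p$ lies in $X$ or meets $X$ in at most two points.
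\end{proposition}
\begin{proof}
Fix $C \subset V(x_{e+1}, \dots, x_n)$, with an affine parameter $t$ vanishing at $p$. Let $\Lambda \subset S_d$ be the space of forms restricting to multiples of $t^{ed}$ on $C$. For the first claim, we show that the action map $GL_{n+1} \times \Lambda \to S_d$ is dominant. At a form $\sum_{i>e} x_i G_i$, the image of its differential contains $\Lambda + \sum_{i>e} S_1G_i$. The hypothesis says that $(n-e)(e+1) \geq ed$. So we can choose the $G_i$ to restrict to powers of $t$ in such a way that the spaces $S_1G_i|_C$ together contain $1, t, \dots, t^{ed-1}$. The differential is then surjective.

Now let $e \geq 2$. The space $\Lambda$ contains $(I_C)_d$, and $I_C$ is generated in degree at most two. So the restriction of $\Lambda$ to a line through $p$ has dimension $d$, except for the one-parameter family of secant and tangent lines of $C$, where it has dimension at least $d-1$. The binary forms that vanish at $p$ and at no more than one other point form, together with zero, a cone of dimension two. The lines through $p$ form a $\PP^{n-1}$. Since $d-2 > n-1$ and $d-3 > 1$, a general member of $\Lambda$ restricts into this cone on none of them.
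\end{proof}

\end{document}
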